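# An almost sure Weyl law for the Pollicott–Ruelle resonances of contact Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weyl asymptotics for Pollicott–Ruelle resonances in strips, with no pinching or band gap assumption. For almost every contact Anosov flow in dimension three, and for every contact Anosov flow in any dimension with almost every potential, the resonances concentrate with the Weyl density on vertical lines given by the Lyapunov exponents. For typical flows in higher dimension we obtain the law for the first line, and for all lines along a sequence of frequencies. In particular, the upper bound of Datchev–Dyatlov–Zworski is attained by a dense set of flows in every dimension.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $2d+1$, and $\alpha$ a smooth contact form whose Reeb field $X$ generates an Anosov flow $\varphi_t$. Write $\Xi=\ker\alpha=E_s\oplus E_u$. The measure $\mathrm{vol}=|\alpha\wedge(d\alpha)^d|/d!$ is invariant and ergodic.

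For $V\in C^\infty(M,\mathbb R)$ let $P=X+V$. The *resonances* are the poles of the meromorphic continuation of $R(\lambda)=(\lambda-P)^{-1}$, counted with the rank of the residue. Put
$$N(\omega,b)=\#\{\text{resonances }\lambda:\ \operatorname{Re}\lambda>-b,\ |\operatorname{Im}\lambda|\le\omega\}.$$

### Previous results

Datchev, Dyatlov and Zworski [DDZ] proved, for $V=0$, that a unit window at height $\omega$ contains $O(\omega^d)$ resonances. Hence $N(\omega,b)=O(\omega^{d+1})$. In the other direction the following is known.

* For hyperbolic manifolds, the resonances are given by Laplace eigenvalues [DFG].
* Faure and Tsujii [FT1, FT2] showed that the resonances lie asymptotically in vertical bands. They proved a Weyl law, even in short windows, for *isolated* bands, and concentration on a line for an isolated first band. Isolation requires pinching or a specially chosen potential. For $d=1$ and $V=0$ the bands are $-(k+\frac12)[\mu_{\min},\mu_{\max}]$, where $\mu_{\min},\mu_{\max}$ are the extreme expansion rates. All but finitely many overlap unless $\mu_{\min}=\mu_{\max}$, and all overlap if $\mu_{\max}\ge3\mu_{\min}$.
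* Without a gap, the best lower bound I know is sublinear: for each $\delta<1$ there is $b$ with $N(\omega,b)\ge c\,\omega^\delta$ for large $\omega$. This is due to Jin and Tao [JT], after Jin and Zworski [JZ]. Jin and Tao remark that a general matching lower bound "seems very difficult to obtain".

### New results

Let $\chi_1\ge\dots\ge\chi_d>0$ be the positive Lyapunov exponents of vol, and $\bar V$ the mean of $V$. Set
$$\gamma_k=\sum_{j=1}^d(k_j+\tfrac12)\chi_j-\bar V\quad(k\in\mathbb N_0^d),\qquad c_M=\frac{2\,\mathrm{vol}(M)}{(d+1)(2\pi)^{d+1}}.$$
For $b\notin\{\gamma_k\}$, the *Weyl law at $b$* is the statement
$$\lim_{\omega\to\infty}\omega^{-d-1}N(\omega,b)=c_M\,\#\{k:\gamma_k<b\}.\tag{W}$$

"Almost every $f\in C^\infty(M,\mathbb R)$" is meant in the sense of prevalence [HSY]: there is a compactly supported probability measure for which every translate of the exceptional set is null. In particular the good set is dense. Our measure is the law of
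$$f=\sum_{j\ge1}j^{-a_j}\xi_je_j.\tag{1}$$
Here $(e_j)$ is a real orthonormal basis of eigenfunctions of a fixed Laplacian $\Delta$, the $\xi_j$ are independent and uniform in $[-1,1]$, and $a_j\ge0$ increases slowly to infinity.

**Theorem 1.** For every contact Anosov flow, every $V$ and every $b$,
$$\limsup_{\omega\to\infty}\ \omega^{-d-1}\sum_{|\operatorname{Im}\lambda|\le\omega}(\operatorname{Re}\lambda+b)_+\le c_M\sum_k(b-\gamma_k)_+ .$$

**Theorem 2.** For every contact Anosov flow and almost every $V$, (W) holds for all $b\notin\{\gamma_k\}$.

To vary the flow, fix $\Xi$ and a reference form $\alpha_{\rm ref}$. Let $Y_f$ be the contact vector field with $\alpha_{\rm ref}(Y_f)=f$. It is linear in $f$, and for $f>0$ it is the Reeb field of $\alpha_{\rm ref}/f$. So the Anosov Reeb fields form an open subset $\mathcal A$ of $C^\infty(M,\mathbb R)$. By Gray's theorem, this accounts for all small contact perturbations up to conjugacy.

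**Theorem 3.** Let $V=0$.

(a) If $\dim M=3$, then for almost every $X\in\mathcal A$, (W) holds for all $b\notin\{\gamma_k\}$.

(b) In any dimension there is an open dense set $\mathcal U\subset\mathcal A$ such that, for almost every $X\in\mathcal U$:

* (W) holds for all $b<\gamma_0+\chi_d$ with $b\ne\gamma_0$;
* (W) holds for all $b\notin\{\gamma_k\}$ along one sequence $\omega_i\to\infty$.

For these flows $N(\omega,b)\asymp\omega^{d+1}$ for every $b>\gamma_0$. Consequently the bound of [DDZ] is attained, up to a constant, in a positive proportion of unit windows.

I do not prove (W) for every flow. Nor do I prove it for generic Riemannian metrics, which form a smaller class of perturbations.

### Method

We count the singular values of a frequency-localized propagator up to times $c\log\omega$ (§5). A comparison of the times $t$ and $2t$ shows that eigenvalues follow singular values unless the resolvent is superpolynomially large (§6). A Wegner-type estimate makes that event unlikely (§4). It rests on the fact that products of approximate resonant and coresonant states are never very small (§3).

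The Heisenberg model and its Taylor expansion come from Faure and Tsujii [FT2], and the local norms from [BT, FRS]. Regularizing a non-self-adjoint operator by noise follows Hager and Sjöstrand [HS]. Lemma 10 is inspired by the avalanche principle [GS]. Nonvanishing of products of resonant states was used, in a special case, in [CDDP].

## 2. Preliminaries

Fix $\beta>0$. Once $\beta$ and the window $g$ of §5 are fixed, each estimate in §§2–5 involves finitely many derivatives of $X$ and $V$. It therefore holds uniformly in a $C^\infty$-neighbourhood $\mathcal F$ of a given $P_0$. We shrink $\mathcal F$ finitely many times without comment. The positive constants $C,c,\theta$ may depend on $\mathcal F,\beta,g$, but not on the large parameter $\omega$.

We use the anisotropic spaces $\mathcal H^l$, $|l|\le2$, of [FS]. Their Sobolev order is $l+m$ near the annihilator of $\mathbb RX\oplus E_u$ and $l-m$ near that of $\mathbb RX\oplus E_s$, with $m$ large. By [B], the same spaces serve for all nearby $X$. We use the following standard facts.

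**(A1)** [FS, B] $C^\infty$ is dense in $\mathcal H^l$, and $H^k\subset\mathcal H^l\subset H^{-k}$ for large $k$. A differential operator of order $j\le1$ maps $\mathcal H^l$ to $\mathcal H^{l-j}$, with norm controlled by a $C^k$ norm of its coefficients. The operator $P$ generates a strongly continuous semigroup with $\|e^{tP}\|\le Ce^{(C_0-1)t}$. The resolvent is meromorphic for $\operatorname{Re}\lambda>-\beta-6$, and spectral projectors of discs depend continuously on $P$.

**(A2)** ([DZ, Prop. 3.4], [B]) Let $S=h^{-1/2}\psi(h^2\Delta)$, where $\psi$ is a bump function at $0$ and $h$ is small. For $\operatorname{Re}\lambda>-\beta-6$ and $|\lambda|\le h^{-1/2}$, the inverse $R_0(\lambda)=(\lambda-P+S^2)^{-1}$ exists on each $\mathcal H^l$ and has norm at most $h^{-C}$.

**(A3)** [BL] Zero is a simple resonance of $X$. Its projector $\Pi_0$ is the mean.

Facts (A1) and (A2) also hold for the Lie derivative on sections of $\Xi^*$.

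Take $h=\omega^{-5}$ and let $F(\lambda)=1-SR_0(\lambda)S$ act on the range of $S$. Its size and its norm are at most $\omega^C$, and
$$R=R_0+R_0SF^{-1}SR_0,\qquad F^{-1}=1+SRS.\tag{2}$$
Let $\Omega=\{-\beta-2\le\operatorname{Re}\lambda\le C_0,\ |\operatorname{Im}\lambda|\le\omega^2\}$, and let $\Omega^+$ be its $1$-neighbourhood. Apply Jensen's formula to $\det F$ on discs centred on $\operatorname{Re}\lambda=C_0$, where $\|F^{-1}\|\le\omega^C$. It shows that $\Omega^+$ contains at most $\omega^{C_1}$ resonances. Put $r_\omega=\omega^{-C_1-1}$.

**Definition.** $P$ is *$(\omega,K)$-tempered* if $\|R(\lambda)\|_{\mathcal H^0\to\mathcal H^0}\le\omega^K$ for all $\lambda\in\Omega$ at distance at least $r_\omega$ from the resonances.

## 3. Products of resonant and coresonant states

We treat two cases together. In the *potential case*, $X$ is fixed and $\mathbf X=X$ acts on functions. In the *flow case*, $V=0$ and $\mathbf X$ is the Lie derivative on sections of $\Xi^*\oplus\mathbb C$.

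Let $D$ be a small disc around $0$ containing no other resonance of $X$ on functions, with no resonance of $\mathbf X$ on $\partial D$. Let $\Pi$ be the spectral projector of $\mathbf X$ for $D$. Its range is $\mathcal E\oplus\mathbb C1$, where $\mathcal E$ is a finite-dimensional space of sections of $\Xi^*$. In the potential case $\mathcal E=0$.

Let $\mathfrak R$ be the algebra of operators on this range generated by $\mathbf X\Pi$ and the $\Pi q\Pi$, $q\in C^\infty(M)$. Its elements are block diagonal. Define
$$\mathcal U=\{X\in\mathcal A:\ 0\oplus\Pi_0\in\mathfrak R\text{ for some such }D\}.$$

This set is open. Indeed, for nearby $X$ the same expression in the generators has spectrum near $0$ on $\mathcal E$ and near $1$ on $\mathbb C1$. Applying to it the normalized characteristic polynomial of its first block gives $0\oplus\Pi_0$ again, with locally bounded degree and coefficients.

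**Lemma 4.** In the flow case assume $X\in\mathcal U$. Let $k$ be large and $\operatorname{Re}\lambda\le C$. Let $a\in\mathcal H^1$ and $b\in(\mathcal H^0)'$ have norm at most $1$ and scalar components $a_0,b_0$. Suppose that
$$\|(\mathbf X+V-\lambda)a\|_{\mathcal H^0}\le\eta,\qquad|\langle qa,b\rangle|\le\eta\|q\|_{C^k}\quad\text{for all }q\in C^\infty(M).$$
Then $|\langle a_0,\phi\rangle\langle\psi,b_0\rangle|\le C\eta^\theta\|\phi\|_{C^k}\|\psi\|_{C^k}$ for all smooth $\phi,\psi$. The constants do not depend on $\lambda$.

*Proof.* Normalize $\phi,\psi$ and fix smooth $q_1,\dots,q_j$. For $t_i\ge0$ and $t=\sum t_i$,
$$\psi\, e^{t_j\mathbf X}q_j\cdots q_1e^{t_0\mathbf X}\phi=q\,e^{t(\mathbf X+V)}\qquad\text{with }\|q\|_{C^k}\le Ce^{Ct}.$$
Duhamel's formula gives $e^{t(\mathbf X+V)}a=e^{t\lambda}a+O(\eta e^{Ct})$. So this operator, applied to $a$ and paired with $b$, gives $O(\eta e^{Ct})$. Taking Laplace transforms,
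$$G(s_0,\dots,s_j)=\big\langle\psi(s_j-\mathbf X)^{-1}q_j\cdots q_1(s_0-\mathbf X)^{-1}\phi a,\ b\big\rangle=O(\eta)$$
when all $\operatorname{Re}s_i$ are large.

Choose a bounded connected open set that contains $\partial D$, meets this half-plane, and has no resonance in its closure. There $G=O(1)$. The two-constants theorem, applied in one variable at a time, gives $G=O(\eta^\theta)$ on $(\partial D)^{j+1}$.

Integrating against powers of the $s_i$ gives $\langle\psi\, r\,\Pi(\phi a),b\rangle=O(\eta^\theta)$ for each fixed $r\in\mathfrak R$. Take $r=0\oplus\Pi_0$. ∎

**Lemma 5.** $\mathcal U$ is dense in $\mathcal A$. If $d=1$, then $\mathcal U=\mathcal A$.

*Proof.* **Step 1: an identity outside $\mathcal U$.** Let $X\notin\mathcal U$. Then the $\mathfrak R$-module $\mathbb C1$ is a composition factor of $\mathcal E$. Otherwise each composition factor would be killed by an element acting as $1$ on $\mathbb C1$, and a product of these elements would be $0\oplus\Pi_0$. Hence there are $a^0\in\mathcal E$ and a $\Xi$-valued $b^0\in(\mathcal H^0)'$ with
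$$\langle qe^{t\mathbf X}a^0,b^0\rangle=\int q\,d\mathrm{vol}\qquad(q\in C^\infty,\ t\ge0).\tag{3}$$

**Step 2: localization at a closed orbit.** Let $\Gamma$ be a closed orbit, $\Lambda$ the sum of its positive exponents, and $W^s,W^u$ its local weak stable and unstable manifolds. Take a cutoff $0\le\psi\le1$ equal to $1$ near $\Gamma$ and supported close to it. Take a nonzero $g_0\ge0$ in $C_c^\infty((1,2))$. On both bundles put
$$L=\psi\int g_0(t)e^{t\mathbf X}dt.$$
This operator is smoothing microlocally off $\{\xi(X)=0\}$. On that set, at high frequency, the weight defining $\mathcal H^0$ drops by a factor $(Ce^{-\theta t})^m$ in time $t$. By Egorov's theorem, the essential spectral radius of $L$ tends to $0$ as $m\to\infty$. This is the argument of [FRS]; see also Lemma 7.

A generalized eigenvector of $L$ with nonzero eigenvalue lies in the range of every $L^n$, so it is supported in $W^s$. It also lies in $\mathcal H^0$ for all large $m$, so its wavefront set misses the annihilator of $E_u$. In local coordinates with $W^s=\{y=0\}$ it is therefore a finite sum $\sum a_j\,\partial_y^j\delta(y)$ with smooth coefficients. The same holds for the transpose of $L$, with $W^u$ in place of $W^s$.

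The points staying near $\Gamma$ for time $t$ have volume comparable to $e^{-\Lambda t}$. Thus
$$\int L^n1\,d\mathrm{vol}\asymp\varrho^n,\qquad\varrho=\int g_0(t)e^{-\Lambda t}dt.$$
Since $L^n1\ge0$, the function $(z-L)^{-1}1$ has a pole at $\varrho$, and its leading Laurent coefficient is a nonzero positive measure $\nu$ on $W^s$. The transpose gives such a measure $\nu'$ on $W^u$. Both have smooth densities.

Let $\mathcal E_s,\mathcal E_u$ be the generalized eigenspaces at $\varrho$ of $L$ on $\Xi^*$ and of its transpose. They are finite-dimensional. Like $\nu$ and $\nu'$, they depend only on the flow near $\Gamma$.

By (3), $\langle L^jqe^{t\mathbf X}L^ia^0,b^0\rangle=\int L^jqe^{tX}L^i1$ for all $i,j$. Sum the resolvent series and take Laurent coefficients. This gives $(a,b)\in\mathcal E_s\times\mathcal E_u$ with
$$(e^{t\mathbf X}a)\cdot b=(e^{tX}\nu)\,\nu'\qquad\text{for all }t\ge0.\tag{4}$$

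**Step 3: homoclinic segments.** By transitivity and shadowing, any open subset of $W^u$ is joined to any open subset of $W^s$ by arbitrarily long orbit segments. These can be chosen to avoid $\Gamma$ and finitely many given homoclinic orbits.

Consider such a segment from $z$ to $\varphi_tz$. Let $i,j$ be the transversal orders of $a,b$ near its endpoints. Let $a'\in\Xi^*_{\varphi_tz}\otimes\mathbb C$ and $b'\in\Xi_z\otimes\mathbb C$ be values of their top-order symbols. The manifolds $\varphi_{-t}W^s$ and $W^u$ meet transversally along the orbit. So the top-order part of (4) at $z$ reads
$$\langle a',D\varphi_t(z)\,b'\rangle=\begin{cases}0,&i+j>0,\\ \nu(\varphi_tz)\,\nu'(z),&i=j=0.\end{cases}\tag{5}$$
In the second line, all densities are taken with respect to fixed smooth measures on $W^s$ and $W^u$.

**Step 4: the case $d=1$.** By Step 3 the right side of (4) is not always zero, so $a,b\ne0$. Restrict the top coefficient of $a$ to $E_s$. Under the action induced by $L^n$, the supremum of this restriction is $O(\varrho^ne^{-\Lambda n})$. It lies in a generalized eigenspace for $\varrho$, so it vanishes. In the same way, the top coefficient of $b$ takes values in $E_u$.

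Take long segments between open sets where the two top coefficients are bounded below. The left side of (5) then tends to infinity, while the right side is bounded. This contradiction gives $\mathcal U=\mathcal A$.

**Step 5: any $d$.** Fix any pair $(a,b)\in\mathcal E_s\times\mathcal E_u$. We claim that an arbitrarily small perturbation, supported away from $\Gamma$, makes (4) fail as a germ at the start of some new homoclinic segment.

If $a=0$ or $b=0$, take a segment between the sets where $\nu'$ and $\nu$ are positive. No perturbation is needed.

Otherwise take a segment with $a',b'\ne0$. Add to $X$ a contact field supported in a small flow box, far from $\Gamma$, that the segment crosses once. Take its Hamiltonian to be a cutoff times a small quadratic form in the transversal variables. This keeps the segment, and moves $D\varphi_t(z)|_\Xi$ through an open set of symplectic maps.

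The function $B\mapsto\langle a',Bb'\rangle$ is not constant on such a set. If it were, it would be constant on the whole symplectic group by analyticity. It would then be zero, by the symmetry $B\mapsto-B$. This is impossible because the group spans all matrices. So we can violate (5), which proves the claim.

Now repeat this, each time avoiding the segments already chosen. The pairs that satisfy (4) at all chosen segments form an algebraic subset of $\mathcal E_s\times\mathcal E_u$. Each step removes a chosen pair from it. By Noetherianity the set is empty after finitely many steps. By Step 2, the resulting flow lies in $\mathcal U$. ∎

## 4. A Wegner estimate

Let $f$ be as in (1), and let $P_*$ be an arbitrary base point. Put $P=P_*+f$ in the potential case and $P=P_*+Y_f$ in the flow case. In the flow case assume $\mathcal F\subset\mathcal U$.

**Proposition 6.** There is $C$, independent of $P_*$ and $(a_j)$, with the following property. Let $K=C(1+a_{\lceil\omega^C\rceil})$. The probability that $P$ lies in $\mathcal F$ but is not $(\omega,K)$-tempered is at most $\omega^{-2}$.

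*Proof.* Fix $\lambda\in\Omega^+$. In the flow case assume $|\lambda|\ge r_\omega/2$. Let $s$ be the least singular value of $F=F(\lambda)$, and let $\partial_j$ denote the derivative in the coefficient of $e_j$.

**Step 1: a lower bound on the gradient.** Take unit vectors $v,v'$ with $Fv=sv'$ and $F^*v'=sv$. Put
$$u=R_0Sv\in\mathcal H^2,\qquad w=\langle SR_0\,\cdot\,,v'\rangle\in(\mathcal H^{-1})'.$$
Both have norm at most $\omega^C$. We have $(\lambda-P)u=sSv'$. Moreover $\langle Su,v\rangle$ and $w(Sv')$ both equal $1+O(s)$.

Let $\ell(f)=w(fu)$ in the potential case and $\ell(f)=w(Y_fu)$ in the flow case. Then
$$\langle\partial_jF\,v,v'\rangle=-\ell(e_j).$$

In the potential case set $a=u$ and $b=w$. In the flow case, identify $w$ with a distribution using vol. For a function $q$, define the section $H_q$ of $\Xi$ by $\iota_{H_q}d\alpha=-dq$ on $\Xi$. With $q=\alpha(Y_f)$ we have $Y_f=qX+H_q$. Also $H_qu=-H_uq$ and $\operatorname{div}H_u=d\cdot Xu$. Integration by parts gives
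$$\ell(f)=\int q\,\big[(d+1)(Xu)w-du(H_w)\big]\,d\mathrm{vol}.$$
Set $a=(du|_\Xi,u)$ and $b=(-H_w,(d+1)\lambda w)$.

In both cases, after normalizing $a$ and $b$, Lemma 4 applies with $\eta=\omega^C(s+\|\ell\|_{H^{-k}})$. Use the test functions $\overline{Sv}$ and $Sv'$, up to a smooth density. We get $1\le\omega^C(s+\|\ell\|_{H^{-k}})^\theta$. Thus $\|\ell\|_{H^{-k}}\ge\omega^{-C}$ whenever $s\le\omega^{-C}$.

For $k$ large we also have $\|\ell\|_{H^{-k+1}}\le\omega^C$. So $|\ell(e_j)|\ge\omega^{-C}$ for some $j\le J:=\lceil\omega^C\rceil$. Since $\partial_jF^{-1}=-F^{-1}(\partial_jF)F^{-1}$, we conclude:
$$0<s\le\omega^{-C}\quad\Longrightarrow\quad\|\partial_jF^{-1}\|\ge\omega^{-C}s^{-2}\ \text{ for some }j\le J.\tag{6}$$

**Step 2: small singular values are rare.** Let $\eta\le\omega^{-C}$ with $C$ large. Fix $j\le J$, and fix all coefficients except the coefficient $x$ of $e_j$. Let $B$ be the set of $x\in[-1,1]$ for which $P\in\mathcal F$, $\eta/2<s\le\eta$, and the inequality in (6) holds for this $j$.

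Cut $[-1,1]$ into intervals of length at most $\eta^{2/3}$. Consider one that contains a point $x_0\in B$, and let $F_1(x)=F(x_0)+(x-x_0)\partial_jF(x_0)$. For $x\in B$ in this interval, the resolvent identity and (A2) give
$$F-F_1=O(\omega^C\eta^{4/3}),\qquad\partial_jF-F_1'=O(\omega^C\eta^{2/3}).$$
Hence $G=F_1^{-1}$ satisfies $\|G(x)\|\le4/\eta$ and $\|G'(x)\|\ge\omega^{-C}\eta^{-2}$. So some entry of $G$ has logarithmic derivative of modulus at least $\omega^{-C}/\eta$ at $x$.

The entries of $G$ are rational functions of degree at most $\omega^C$. Therefore $x$ is within $\omega^C\eta$ of one of their at most $\omega^C$ zeros and poles. Summing over the intervals gives $|B|\le\omega^C\eta^{1/3}$. Summing over $j$ gives
$$\mathbb P(P\in\mathcal F,\ \eta/2<s\le\eta)\le\omega^CJ^{a_J}\eta^{1/3}.$$

**Step 3: all $\lambda$ at once.** For each $P$, we have $s>0$ for almost every $\lambda$. Summing over dyadic $\eta$ and integrating over the allowed $\lambda$,
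$$\mathbb E\Big[1_{P\in\mathcal F}\int\|F(\lambda)^{-1}\|^{1/4}d^2\lambda\Big]\le\omega^CJ^{a_J}.$$
Outside an event of probability $\omega^{-2}$, the integral is at most $\omega^{C+2}J^{a_J}$. The integrand is subharmonic off the resonances. Apply the mean value inequality on discs of radius $r_\omega/2$, and then (2). In the flow case these discs avoid $\{|\lambda|<r_\omega/2\}$, because $0$ is a resonance. ∎

## 5. Singular values of the propagator

Fix $g\in C_c^\infty(\mathbb R)$ such that $\hat g(\tau)=\int g(s)e^{is\tau}ds$ satisfies $\hat g(0)=0$ and $|\hat g|\le1$ on $\mathbb R$. Let $T$ be a large power of $2$, depending only on the hyperbolicity of the flow. Define
$$\mathcal M=\int g(s)e^{(T+s/\omega)P}ds=\mathfrak m(P),\qquad\mathfrak m(\lambda)=e^{T\lambda}\,\hat g(\lambda/i\omega).$$
Write $\operatorname{rk}(A,s)$ for the rank of the spectral projector $1_{(s,\infty)}(|A|)$, that is, the number of singular values above $s$.

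### 5.1 The Heisenberg model

Let $\mathbb H=\mathbb R^d_x\times\mathbb R^d_y\times\mathbb R_s$, with product
$$(x,y,s)(x',y',s')=\big(x+x',\ y+y',\ s+s'-\tfrac12(xy'-yx')\big).$$
The form $\alpha_0=ds+\frac12(x\,dy-y\,dx)$ is left invariant. For $A\in GL_d(\mathbb R)$ let $\Lambda_A(x,y,s)=(Ax,A^{-\top}y,s)$.

The convolution operator $\mathrm r(a)u(z)=\int a(z')u(zz')\,dz'$ has *symbol* $\pi_\tau(a)=\int a(z)\pi_\tau(z)\,dz$ on $L^2(\mathbb R^d)$, where
$$\pi_\tau(x,y,s)f(q)=e^{i\tau(s-yq-xy/2)}f(q+x).$$
For $a\in C_c^\infty$ and $\tau\neq0$, the integral kernel of $\pi_\tau(a)$ is a Schwartz function. The Plancherel formula reads
$$a(0)=\int\operatorname{tr}\pi_\tau(a)\,d\pi(\tau),\qquad d\pi=(2\pi)^{-d-1}|\tau|^d\,d\tau.$$
Let $\mathsf D_Af(q)=|\det A|^{1/2}f(Aq)$. Direct computation shows that $\Lambda_A^*\,\mathrm r(a)(\Lambda_A^*)^{-1}$ is a convolution operator with symbol $\mathsf D_A\pi_\tau(a)\mathsf D_A^{-1}$.

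### 5.2 Rescaled charts

Partition $M$ into finitely many small simplices. On each, choose a Darboux chart and a Hölder symplectic frame adapted to $E_s\oplus E_u$. Composing with left translations and linear symplectic maps gives charts $\Psi_p:(\mathbb H,0)\to(M,p)$ with $\Psi_p^*\alpha=\alpha_0$, whose differentials at $0$ send the $x$- and $y$-planes to $E_s(p)$ and $E_u(p)$. Put
$$\kappa_p(x,y,s)=\Psi_p(x/\sqrt\omega,\ y/\sqrt\omega,\ s/\omega).$$
In these charts $X=\omega\partial_s$, and $dp:=\omega^{d+1}d\mathrm{vol}$ is Lebesgue measure. Let $A_t(p)$ be the matrix of $D\varphi_t|_{E_s(p)}$.

A local diffeomorphism preserving $\alpha_0$ and fixing $0$ has the form $(v,s)\mapsto(\Phi(v),s+O(|v|^3))$ with $\Phi$ symplectic. Together with the Hölder continuity of the splitting, this gives two estimates. They hold in $C^k$ on balls of radius $R\ge1$, as long as the errors are small:
$$\kappa_{\varphi_tp}^{-1}\,\varphi_t\,\kappa_p=\Lambda_{A_t(p)}+O(R^Ce^{C|t|}\omega^{-1/2}),\tag{7}$$
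$$\kappa_p^{-1}\kappa_{p'}(z')=z\cdot\Lambda_B(z')+O(R^C\omega^{-\theta})\qquad\text{if }p'=\kappa_p(z),\ |z|\le R.\tag{8}$$
Here $B^{\pm1}$ is bounded, and $B=1$ if $p$ and $p'$ lie in the same simplex.

### 5.3 An adapted Hilbert space

Write $\xi=(\xi_x,\xi_y,\tau)$ for the dual variable. Let $o(\xi)\in[-1,1]$ be smooth, and homogeneous of degree $0$ for $|\xi|\ge1$. Near $\{\tau=0\}$ let it be a nonincreasing function of $|\xi_y|/|\xi_x|$ with values $1,0,-1$ at $\frac12,1,2$. Put
$$W(\xi)=\langle\xi\rangle^{m\,o(\xi)},\qquad H=W(D)^{-1}L^2(\mathbb R^{2d+1}),\qquad\widetilde{\mathcal H}=L^2(M,dp;H).$$
This $m$ is unrelated to the one in §2.

Fix $0\le\rho\in C_c^\infty(\mathbb H)$ with $\rho(0)>0$ and $\int\rho^2=1$. Define
$$\mathcal Ju(p)=\rho\cdot(u\circ\kappa_p),\qquad\mathcal J^\dagger v=\frac1\vartheta\int(\rho\,v(p))\circ\kappa_p^{-1}\,dp,\qquad\vartheta=\int\rho^2\circ\kappa_p^{-1}\,dp.$$
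Then $\mathcal J^\dagger\mathcal J=1$. By (8), $\vartheta^{\pm1}$ has bounded derivatives in the charts, and $\vartheta=1+O(\omega^{-\theta})$ away from the faces of the simplices. Let $Z=\mathcal J\mathcal M\mathcal J^\dagger$, so that $Z^n=\mathcal J\mathcal M^n\mathcal J^\dagger$ for $n\ge1$.

We write $Q$ for an orthogonal projection of $H$ onto the span of finitely many orthonormal Schwartz functions $h_i$. It acts pointwise on $\widetilde{\mathcal H}$.

**Lemma 7.** For each $\varepsilon>0$ there are $m$ and $Q$ such that, for large $\omega$, $\|Z\|\le C$ and $\|Z-QZQ\|\le\varepsilon/2$ on $\widetilde{\mathcal H}$.

*Proof.* $Z$ has an operator-valued kernel $Z(p,p')$, whose support has bounded measure in each variable. The kernel has the form
$$v\mapsto\int\phi(z,s)\,v\big(\Phi(z)+(0,0,s)\big)\,ds,$$
with $\phi$ in a bounded set of compactly supported smooth functions. By (7) and (8), $\Phi$ is within $o(1)$ of a left translate of some $\Lambda_A$. If $T$ is large, $\|A\|\le1/10$.

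The integral in $s$ makes this operator smoothing outside any conic neighbourhood of $\{\tau=0\}$. In a thin such neighbourhood, $\xi'=D\Phi^\top\xi$ is close to $(A^\top\xi_x,A^{-1}\xi_y,0)$. There are two cases.

* If $|\xi_y|\le|\xi_x|/10$, then $o(\xi)=1$. Either $o(\xi')\le0$, or $|\xi'|\le|\xi|/4$.
* Otherwise $o(\xi')=-1$. Either $o(\xi)\ge0$, or $|\xi'|\ge4|\xi|$.

In every case $W(\xi')/W(\xi)\le2^{-m}$ for large $|\xi|$.

Now use Egorov's theorem and $L^2$ boundedness for symbols of type $(1-\delta,\delta)$. They show that $Z(p,p')$ is an operator of norm at most $C2^{-m}$ on $H$, plus a member of a precompact family of compact operators. Here $C$ does not depend on $m$. Choose $m$ large, then $Q$ large, and apply Schur's test. ∎

### 5.4 Comparison with the model

Let $C_l=QZ^lQ$. The maps $Q\mathcal J$ from $L^2(M,dp)$ and $\mathcal J^\dagger Q$ to $L^2(M,dp)$ are bounded. Hence $\|C_l\|\le Ce^{C_2l}$, with $C_2\ge T\sup|V|$ independent of $m$ and $Q$.

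Put $a_i=\rho\,\overline{W(D)^2h_i}$ and $b_i(z)=(\rho h_i)(z^{-1})$. Let $\mathcal O$ be the column $(\pi_\tau(a_i))_i$ and $\mathcal I$ the row $(\pi_\tau(b_i))_i$. For $p\in M$ write $p_i=\varphi_{iT}p$, and for $i\le j$ set
$$\mathcal G_{ij}=\hat g(\tau)^{j-i}\exp\Big(\int_{iT}^{jT}V(\varphi_tp)\,dt\Big)\,\mathsf D_{A_{(j-i)T}(p_i)}.$$
Then $\mathcal G_{ij}\mathcal G_{jl}=\mathcal G_{il}$.

**Lemma 8.** Let $\mathbf H=(c_{ij}C_{j-i})_{0\le i,j\le n}$, where $|c_{ij}|\le1$ and $c_{ij}=0$ for $j\le i$. Let $\mathbf H(p,\tau)=(c_{ij}\,\mathcal O\mathcal G_{ij}\mathcal I)$. If $n\to\infty$, $n\le c\log\omega$ and $s\ge e^{-(\beta+1)nT}$, then
$$\iint\operatorname{rk}(\mathbf H(p,\tau),2s)-o(1)\ \le\ \frac{\operatorname{rk}(\mathbf H,s)}{\omega^{d+1}}\ \le\ \iint\operatorname{rk}(\mathbf H(p,\tau),s/2)+o(1).$$
The integrals are with respect to $d\mathrm{vol}(p)\,d\pi(\tau)$.

*Proof.* The kernel of $\mathbf H$ is bounded by $e^{Cn}$, and its support has measure at most $e^{Cn}$ in each variable. So $\|\mathbf H\|\le e^{Cn}$ and $\operatorname{tr}\mathbf H^*\mathbf H\le e^{Cn}\omega^{d+1}$. The corresponding bounds hold for the symbols, by Plancherel.

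It suffices to compare the traces of $\phi(\mathbf H^*\mathbf H)$, where $\phi(x)=x\psi(x)$ interpolates between two of the cutoffs in the statement. The Lipschitz norm of $\psi$ is at most $e^{Cn}$. By Jackson's theorem we may replace $\psi$ by a polynomial of degree $n'\le e^{Cn}$. This changes both normalized traces by $O(e^{-n})$.

Write the trace of the $j$-th diagonal block as the integral over $p$ of its kernel at $(p_j,p_j)$. This value involves chains of at most $2n'+2$ kernels. The flow is $e^{C|t|}$-Lipschitz for the metric $\omega|\cdot|_\Xi^2+\omega^2\alpha^2$. So when the points of a chain are flowed back to time $0$, each step has length at most $e^{Cn}$. The chain therefore stays in balls of radius $e^{Cn}$ in the charts $\kappa_{p_i}$.

Discard the $p$ for which some $p_i$ is within $\omega^{-1/4}$ of a face. They have volume $O(n\omega^{-1/4})$. For the other $p$, apply (7) and (8). Up to $O(e^{Cn}\omega^{-\theta})$, the kernel of $C_{j-i}$ in these charts is that of
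$$e^{\int_{iT}^{jT}V(\varphi_tp)dt}\ \mathrm r(a)\,\mathrm r(g)^{j-i}\,\Lambda^*_{A_{(j-i)T}(p_i)}\,\mathrm r(b).$$
Here $\mathrm r(g)$ is convolution along the centre. Expanding $\psi$ in Chebyshev polynomials shows that its operator Lipschitz norm is at most $e^{Cn}$. Thus passing to the model changes the diagonal value by $O(e^{Cn}\omega^{-\theta})$.

Finally, conjugate the model by $\operatorname{diag}(\Lambda^*_{A_{iT}(p)})$. This preserves diagonal values at the origin. It produces a convolution operator whose symbol is unitarily equivalent to $\mathbf H(p,\tau)$. Apply the Plancherel formula. The total error is $O(e^{-n}+e^{Cn}\omega^{-\theta})$, which is $o(1)$ if $c$ is small. ∎

### 5.5 The count

Let $\sigma_1\le\dots\le\sigma_d$ be the singular values of $D\varphi_t|_{E_s(p)}$ for a fixed Riemannian metric. Define the finite-time exponents $\gamma_k(t,p)$ by
$$e^{-t\gamma_k(t,p)}=e^{\int_0^tV(\varphi_{t'}p)\,dt'}\prod_j\sigma_j^{k_j+1/2}.$$
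By the theorems of Oseledets and Birkhoff, $\gamma_k(t,p)\to\gamma_k$ for almost every $p$. With $t=nT$, put
$$\mathcal R_n(s)=\iint\#\{k:\ |\hat g(\tau)|^ne^{-t\gamma_k(t,p)}>s\}\ d\mathrm{vol}(p)\,d\pi(\tau).$$

**Proposition 9.** Let $\varepsilon$ in Lemma 7 be small enough. If $n\to\infty$, $n\le c\log\omega$ and $s\ge e^{-\beta t}$, then
$$\mathcal R_n(Cs)-o(1)\le\omega^{-d-1}\operatorname{rk}(Z^n,s)\le\mathcal R_n(s/C)+o(1).$$

*Proof.* Call an operator *negligible* if its norm is $O(e^{-(\beta+1)t})$. We only use blocks with $j-i\ge n/3$.

**Reduction to polynomials.** Choose $\delta>0$ so small that matrices of such blocks $\mathcal O\mathcal G_{ij}\mathcal I$ are negligible when $|\hat g(\tau)|\le\delta$, and that these $\tau$ do not contribute to $\mathcal R_n$. The other $\tau$ lie in a compact subset of $\mathbb R\setminus\{0\}$, because $\hat g(0)=0$. There $\mathcal I$ maps $L^2$ to Schwartz functions, and $\mathcal O$ maps functions of polynomial growth to $L^2$, with uniform bounds.

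Let $\mathcal Tf$ be the Taylor polynomial of $f$ at $0$ of degree less than $k_0$, and let $\mathrm{Pol}$ be the space of such polynomials. For Schwartz $f$,
$$|(f-\mathcal Tf)(Aq)|\le C\|A\|^{k_0}|q|^{k_0}.$$
So for large $k_0$, replacing $\mathcal O\mathcal G_{ij}\mathcal I$ by $\mathcal O\mathcal G_{ij}\mathcal T\mathcal I$ is a negligible change.

Up to bounded factors, the singular values of $\mathcal G_{0n}|_{\rm Pol}$ are $|\hat g(\tau)|^ne^{-t\gamma_k(t,p)}$ with $|k|<k_0$. The terms with $|k|\ge k_0$ are negligible. Also $\|\mathcal G_{ij}^{-1}|_{\rm Pol}\|\le Ce^{C_3(j-i)}$. The numbers $\delta,k_0,C_3$ do not depend on $\varepsilon$.

**Upper bound.** Write $Z=Z_0+Z_1$ with $Z_1=QZQ$. Expanding according to the first and last occurrence of $Z_1$,
$$Z^n=Z_0^n+\sum_{i=0}^{n-1}Z_0^iZ_1Z_0^{n-1-i}+\sum_{\substack{i,j\ge1\\ i+j\le n}}Z_0^{i-1}Z_1\,C_{n-i-j}\,Z_1Z_0^{j-1}.$$
For small $\varepsilon$, everything is negligible except the terms of the last sum with $i,j\le n/3$.

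Those terms equal $\mathbf O\mathbf H\mathbf I$, where $\mathbf H$ has the block $\varepsilon^{i+j}C_{n-i-j}$ in position $(i,n-j)$. The row $\mathbf O=(\varepsilon^{-i}Z_0^{i-1}Z_1)_i$ and the analogous column $\mathbf I$ are bounded, because $\|Z_0\|\le\varepsilon/2$.

Up to negligible terms, the symbol of $\mathbf H$ has blocks
$$\big(\varepsilon^i\,\mathcal O\,\mathcal G_{0i}^{-1}\big)\ \mathcal G_{0n}\ \big(\varepsilon^j\,\mathcal G_{n-j,n}^{-1}\mathcal T\mathcal I\big).$$
If $\varepsilon<e^{-C_3}/2$, the symbol therefore factors boundedly through $\mathcal G_{0n}|_{\rm Pol}$. Lemma 8 gives the upper bound.

**Lower bound.** For any projection $Q$ as above, $\operatorname{rk}(Z^n,s)\ge\operatorname{rk}(QZ^nQ,s)$. Choose $Q$ so that the spans of the $a_i$ and of the $b_i$ each contain a sufficiently narrow approximate identity on $\mathbb H$. Then $\mathcal O$ is injective on $\mathrm{Pol}$, and $\mathcal T\mathcal I$ maps onto $\mathrm{Pol}$, uniformly on our compact set of $\tau$. Apply Lemma 8 to the single block $C_n$. ∎

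## 6. From singular values to resonances

Write $s_j(A)$ for singular values in decreasing order. Write $\mu$ for eigenvalues, repeated with algebraic multiplicity.

**Lemma 10.** Consider a sequence of Hilbert space operators $A$, and numbers $N,t\to\infty$, with $\|A\|\le e^{Ct}$. Suppose there are $x_0>0$ and a continuous function $\mathcal N$ such that
$$N^{-1}\operatorname{rk}(A^l,e^{-ltx})\to\mathcal N(x)\qquad(l=1,2,\ \ x<x_0).$$
Then
$$\limsup\frac1{Nt}\sum_\mu\log_+|\mu|\le\int_{-\infty}^0\mathcal N(x)\,dx.$$
If also $\|(z-A)^{-1}\|\le e^{Ct}$ for $|z|=1$, then the limit exists and equality holds.

*Proof.* We have $(Nt)^{-1}\sum\log_+s_j(A)\to\int_{-\infty}^0\mathcal N$. So the first claim follows from Weyl's inequality.

For the second, fix a small $\delta>0$ and put $\epsilon=e^{-\delta t}$. Write $A=UD$ in polar form. Let $P_+=1_{(1/\epsilon,\infty)}(D)$ have rank $r$, and let $1_{(\epsilon,1/\epsilon]}(D)$ have rank $q$. Then $q/N\to\mathcal N(\delta)-\mathcal N(-\delta)$.

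Factor $D=D'D''$, with $D'=\max(D,1/\epsilon)$ and $D''=\min(1,\epsilon D)$. Then $A^2=UD'(D''UD'')D'$. Let $r'=\min(r,\operatorname{rk}(A^2,\epsilon^{-2}))$, so $r'=r-o(N)$. The hypothesis gives
$$\prod_{j\le r'}s_j(A^2)=e^{o(Nt)}\prod_{j\le r'}s_j(A)^2.$$
Taking $r'$-th exterior powers, we obtain $\prod_{j\le r'}s_j(D''UD'')\ge e^{-o(Nt)}$.

The operator $D''UD''$ is a contraction. So all but $o(N)$ of its first $r$ singular values are at least $\sqrt\epsilon$. It differs from $P_+UP_+$ by an operator of rank at most $2q$ plus $O(\epsilon^2)$. Hence, on the range of $P_+$, at most $2q+o(N)$ singular values of $P_+UP_+$ are below $\sqrt\epsilon/2$. Raise them to $\sqrt\epsilon/2$, changing only this block of $U$, and call the result $U'$.

Put $A_0=UD\,1_{[0,\epsilon]}(D)$ and $A'=A_0+U'P_+D$. Then $A-A'$ has rank at most $3q+o(N)$. For $|z|\ge1$ let
$$d_A(z)=\det\big(1-(z-A_0)^{-1}(A-A_0)\big),$$
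and define $d_{A'}$ in the same way. For $|z|=1$, computing on the range of $P_+$,
$$|d_{A'}(z)|=\det D\cdot\big|\det\big(z^{-1}P_+U'P_++O(\epsilon)\big)\big|\ge(\sqrt\epsilon/4)^r\prod_{j\le r}s_j(A).$$
By the resolvent bound,
$$|d_{A'}/d_A|=\big|\det\big(1+(z-A)^{-1}(A-A')\big)\big|\le e^{Ct(3q+o(N))}.$$
By Jensen's formula, $\sum\log_+|\mu|$ is the mean of $\log|d_A|$ on the unit circle. Therefore
$$\liminf\frac1{Nt}\sum_\mu\log_+|\mu|\ge\int_{-\infty}^0\mathcal N-C\delta-C\big(\mathcal N(\delta)-\mathcal N(-\delta)\big).$$
Let $\delta\to0$. ∎

From now on assume also that $\varepsilon<e^{-T\beta}$.

**Lemma 11.** For large $\omega$, the eigenvalues of $Z$ in $\{|z|>e^{-T\beta}\}$ are the values $\mathfrak m(\lambda)$ in that region, where $\lambda$ runs over the resonances in $\Omega$ with multiplicity.

If $P$ is $(\omega,K)$-tempered and $b<\beta$, there is $b'=b+o(1)$ such that $\|(z-Z)^{-1}\|\le\omega^{K+C}$ on the circle $|z|=e^{-Tb'}$.

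*Proof.* On $\mathcal H^0$, for $n\ge1$,
$$\mathcal M^n=\frac1{2\pi i}\int_{\operatorname{Re}\lambda=C_0}\mathfrak m(\lambda)^nR(\lambda)\,d\lambda.$$
Push the part $|\operatorname{Im}\lambda|\le\omega_1$ of the line to $\operatorname{Re}\lambda=-\beta_1$. Choose $\omega_1\in[\omega^2/2,\omega^2]$ and $\beta_1\in[\beta+1,\beta+2]$ so that the new path stays at distance $2r_\omega$ from the resonances. On this path $|\mathfrak m|\le e^{-T\beta}/2$ and $\int|\mathfrak m|\,|d\lambda|\le\omega^C$.

Let $\mathcal C$ consist of this path and the boundary of the union of the $r_\omega$-discs around the resonances crossed. Summing the Neumann series and continuing in $z$,
$$(z-\mathcal M)^{-1}-z^{-1}=\frac1{2\pi i}\int_{\mathcal C}\frac{\mathfrak m(\lambda)}{z(z-\mathfrak m(\lambda))}R(\lambda)\,d\lambda.\tag{9}$$
By residues, the spectral projector of $\mathcal M$ at $\mu$ is the sum of the projectors of the resonances with $\mathfrak m(\lambda)=\mu$.

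On the dense subspace $L^2(M;H^k)$ of $\widetilde{\mathcal H}$,
$$(z-Z)^{-1}-z^{-1}=\mathcal J\big((z-\mathcal M)^{-1}-z^{-1}\big)\mathcal J^\dagger.\tag{10}$$
This holds for large $z$, and then by meromorphic continuation. The map $\mathcal J$ is injective and the range of $\mathcal J^\dagger$ contains $C^\infty$. So the spectral projectors of $Z$ and $\mathcal M$ have equal ranks.

There are at most $\omega^{C_1}$ resonances in $\Omega^+$. We can therefore choose $b'=b+O(\omega^{-1/2})$ so that the circle stays at distance $\sqrt\omega\,r_\omega$ from their images. Since $|\mathfrak m'|\le C$ on $\Omega^+$, formulas (9) and (10) give $\|Q(z-Z)^{-1}Q\|\le\omega^{K+C}$ on the circle. Conclude from the identity
$$(z-Z)^{-1}=G+GZ_1G+GZ_1(z-Z)^{-1}Z_1G,\qquad G=(z-Z_0)^{-1}.\qquad∎$$

Define the classical quantities
$$\mathcal L_t(b)=\int_M\sum_k(b-\gamma_k(t,p))_+\,d\mathrm{vol}(p),\qquad\mathcal D_\beta(t)=\int_{-\infty}^\beta(\mathcal L_t-\mathcal L_{2t})\,db.$$
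The numbers $e^{t(b-\gamma_k(t,p))}$ are the singular values of a cocycle, namely a weighted sum of symmetric powers of $D\varphi_t|_{E_s}$. The function $\sum\log_+s_j$ is subadditive under products. Hence $\mathcal L_{2t}\le\mathcal L_t$. Along powers of $2$,
$$\mathcal L_t(b)\ \downarrow\ \mathcal L_\infty(b)=\mathrm{vol}(M)\sum_k(b-\gamma_k)_+,\qquad\text{and so}\qquad\sum_i\mathcal D_\beta(2^i)<\infty.\tag{11}$$

For $b<\beta$, summing over the eigenvalues of $Z$, put
$$S_g(\omega,b)=\omega^{-d-1}\sum_\mu\big(b+T^{-1}\log|\mu|\big)_+,\qquad U_g(b)=\int\mathcal L_\infty\big(b+T^{-1}\log|\hat g(\tau)|\big)\,d\pi(\tau).$$
Let $t_\omega$ be the largest power of $2$ with $2t_\omega/T\le c\log\omega$, where $c$ is as in Proposition 9.

**Proposition 12.** Fix $g$ and $b<\beta$.

(i) For every $P\in\mathcal F$, $\limsup_{\omega\to\infty}S_g(\omega,b)\le U_g(b)$.

(ii) For every $K$ there is $\delta(K)>0$ with the following property. If $P\in\mathcal F$ is $(\omega,K)$-tempered, $1/\omega\le\delta(K)$ and $\mathcal D_\beta(t_\omega)\le\delta(K)$, then $S_g(\omega,b)\ge U_g(b)-1/K$.

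The neighbourhood $\mathcal F$ does not depend on $K$.

*Proof.* Take any sequence $P\in\mathcal F$, $\omega\to\infty$, with $\mathcal D_\beta(t)\to0$, where $t=t_\omega=nT$. By (11) this includes a constant sequence $P$.

The measures $\mathcal L_t''=\int\sum_k\delta_{\gamma_k(t,p)}\,d\mathrm{vol}$ are locally uniformly bounded and supported in a fixed half-line. Pass to a subsequence along which $\mathcal L_t''$ and $\mathcal L_{2t}''$ converge vaguely. Since $\mathcal D_\beta(t)\to0$, the limits agree on $(-\infty,\beta)$. Call the common limit $\nu$.

By Proposition 9, for $l=1,2$ and $x<\beta$,
$$\omega^{-d-1}\operatorname{rk}(Z^{ln},e^{-ltx})\to\mathcal N(x):=\int\nu\big((-\infty,\ x+T^{-1}\log|\hat g(\tau)|)\big)\,d\pi(\tau).$$
The function $\mathcal N$ is continuous, because the positive level sets of $|\hat g|$ are finite. Moreover
$$\int_{-\infty}^b\mathcal N=\lim\int\mathcal L_t\big(b+T^{-1}\log|\hat g|\big)\,d\pi\ \ge\ \limsup U_g(b),$$
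with equality when $P$ is constant.

Lemma 10, with $N=\omega^{d+1}$ and $A=(e^{Tb}Z)^n$, gives (i).

For (ii), take a sequence of counterexamples with $K$ fixed. Let $A=(e^{Tb'}Z)^n$, with $b'$ from Lemma 11. The identity
$$\frac1{z-x^n}=\frac1n\sum_{\zeta^n=z}\frac{\zeta/z}{\zeta-x}$$
gives $\|(z-A)^{-1}\|\le\omega^{K+C}\le e^{C_Kt}$ on the unit circle. By Lemma 10, $S_g(\omega,b')\to\int_{-\infty}^b\mathcal N$. By convexity and the upper bound, $S_g$ is uniformly Lipschitz near $b$. So $S_g(\omega,b)$ has the same limit, a contradiction. ∎

## 7. Proofs of the theorems

Let
$$\Sigma(\omega,b)=\omega^{-d-1}\sum_{|\operatorname{Im}\lambda|\le\omega}(\operatorname{Re}\lambda+b)_+,\qquad U(b)=c_M\sum_k(b-\gamma_k)_+=\pi([-1,1])\,\mathcal L_\infty(b).$$
On $\Omega$ we have
$$|\mathfrak m(\lambda)|=e^{T\operatorname{Re}\lambda}\big(|\hat g(\operatorname{Im}\lambda/\omega)|+O(1/\omega)\big).\tag{12}$$
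The admissible functions $|\hat g|$ uniformly approximate every continuous function $\mathbb R\to[0,1]$ with compact support away from $0$.

### Proof of Theorem 1

Choose $g$ with $|\hat g|\ge e^{-T\epsilon}$ on $I=\{\frac12\le|\tau|\le1\}$, and $|\hat g|\le\epsilon$ outside the $\epsilon$-neighbourhood of $I$. By Lemma 11 and (12), for large $\omega$ the part of $\Sigma(\omega,b)$ with $|\operatorname{Im}\lambda|\ge\omega/2$ is at most $S_g(\omega,b+2\epsilon)$.

Apply Proposition 12(i) and let $\epsilon\to0$. The upper limit of this part is at most $(1-2^{-d-1})U(b)$. Sum over dyadic blocks. ∎

### Proof of Theorems 2 and 3

**The decay of $\mathcal D_\beta$.** We may assume that $\mathcal F$ has compact closure in $C^3$, consisting of operators $X+V$ with $X$ Anosov and volume preserving, hence ergodic. The functions $\int^\beta\mathcal L_t\,db$ are continuous on this closure. If $\int^\beta\mathcal L_\infty\,db$ is also continuous, then (11) and Dini's theorem give $\mathcal D_\beta(2^i)\to0$ uniformly on $\mathcal F$. Call such $(\mathcal F,\beta)$ *regular*. There are three regular situations.

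* The flow is fixed and only $V$ varies.
* $V=0$ and $d=1$. Then $\gamma_k=(2k+1)\gamma_0$, and $\gamma_0$ is continuous because it is the mean of $-\frac12\log|\det D\varphi_1|_{E_s}|$.
* $V=0$, $\beta<\gamma_0+\chi_d$ at $P_0$, and $\mathcal F$ is small. The exponent $\chi_d$ is the supremum over $t$ of the means of $-t^{-1}\log\|D\varphi_t|_{E_s}\|$, so it is lower semicontinuous. Thus only $k=0$ contributes nearby.

In general, (11) gives a universal rate along a subsequence. Fix $P$, and choose weights $w_\beta>0$ such that $\epsilon_i=\sum_{\beta\in\mathbb N}w_\beta\mathcal D_\beta(2^i)$ is summable. Then
$$\sum_{|j-i|\le\sqrt i}\epsilon_j\le i^{-1/4}$$
for infinitely many $i$. Indeed, the windows with $i=9l^2$ are disjoint, and $\sum_l(9l^2)^{-1/4}=\infty$. For these $i$ put $\omega_i=\lfloor\exp2^i\rfloor$, so that $t_{\omega_i}=2^{i+O(1)}$. For every $\beta$ and $g$, eventually
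$$\mathcal D_\beta(t_{\omega_i})\le(\log\log\omega_i)^{-1/5}.\tag{13}$$

**Choice of the measure.** Cover the parameter space, which is $\mathcal U$ in the flow case, by countably many open sets on each of which one $T$ works. For rational $\epsilon>0$ fix an admissible $g_\epsilon$ with
$$|\hat g_\epsilon|\ge1-\epsilon\ \text{ on }\ \epsilon\le|\tau|\le1-\epsilon,\qquad|\hat g_\epsilon|\le\epsilon\ \text{ on }\ |\tau|\ge1.$$
For each $g_\epsilon$ and all rational $b<\beta$, cover each of these open sets by countably many neighbourhoods $\mathcal F$ on which Propositions 6 and 12 hold. Include also a countable cover of the regular situations by regular neighbourhoods. This gives a countable list of data $(\mathcal F,g,b,\beta)$.

For each item let $\delta^*(\omega)=(\log\log\omega)^{-1/5}$. If the item is regular, add $\sup_{\mathcal F}\mathcal D_\beta(t_\omega)$ to it. Since $\delta^*(\omega)\to0$, there is a function $K(\omega)\to\infty$ with $\delta(K(\omega))\ge\delta^*(\omega)$ for large $\omega$.

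By a diagonal argument, choose $a_j\uparrow\infty$ so slowly that, for every item, the exponent $C(1+a_{\lceil\omega^C\rceil})$ of Proposition 6 is eventually at most $K(\omega)$.

**Conclusion.** Fix any base point $P_*$. By Proposition 6 and the Borel–Cantelli lemma, the following holds almost surely: for each item with $P\in\mathcal F$, the operator $P$ is $(\omega,K(\omega))$-tempered for all large integers $\omega$.

Proposition 12(ii) then gives $\liminf S_g(\omega,b)\ge U_g(b)$. For regular items this holds along all integers. By (13), it holds for all items along $(\omega_i)$.

By Lemma 11 and (12), $S_{g_\epsilon}(\omega,b-\epsilon)\le\Sigma(\omega,b)$ for small $\epsilon$ and large $\omega$. Also $U_{g_\epsilon}(b-\epsilon)\to U(b)$ as $\epsilon\to0$. With Theorem 1, this gives
$$\Sigma(\omega,b)\to U(b)$$
for rational $b$: along the integers in the regular situations, and along $(\omega_i)$ in general. Since $\omega^{d+1}\Sigma$ is nondecreasing in $\omega$, convergence along the integers implies convergence along the reals.

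The functions $\Sigma(\omega,\cdot)$ are convex, with left derivative $\omega^{-d-1}N(\omega,b)$. So their derivatives converge wherever $U$ is differentiable, and this is (W). The first regular situation gives Theorem 2. The other two, with (13) and Lemma 5, give Theorem 3. ∎

**Remark.** Randomness enters only through Proposition 6. The same proof shows that (W) holds at every $b\notin\{\gamma_k\}$ for any $P$ with the following property: for each $\beta$ there is $K$ such that $P$ is $(\omega,K)$-tempered for all large $\omega$. So a contact Anosov flow can violate the Weyl law only if its resolvent grows faster than any polynomial at polynomially small distances from the resonances.

## References

[B] Y. Guedes Bonthonneau, *Perturbation of Ruelle resonances and Faure–Sjöstrand anisotropic space*, arXiv:1806.08125.

[BL] O. Butterley, C. Liverani, *Smooth Anosov flows: correlation spectra and stability*, J. Mod. Dyn. 1 (2007).

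[BT] V. Baladi, M. Tsujii, *Anisotropic Hölder and Sobolev spaces for hyperbolic diffeomorphisms*, Ann. Inst. Fourier 57 (2007).

[CDDP] M. Cekić, B. Delarue, S. Dyatlov, G. Paternain, *The Ruelle zeta function at zero for nearly hyperbolic 3-manifolds*, Invent. Math. 229 (2022).

[DDZ] K. Datchev, S. Dyatlov, M. Zworski, *Sharp polynomial bounds on the number of Pollicott–Ruelle resonances*, arXiv:1208.4330.

[DFG] S. Dyatlov, F. Faure, C. Guillarmou, *Power spectrum of the geodesic flow on hyperbolic manifolds*, Anal. PDE 8 (2015).

[DZ] S. Dyatlov, M. Zworski, *Dynamical zeta functions for Anosov flows via microlocal analysis*, arXiv:1306.4203.

[FRS] F. Faure, N. Roy, J. Sjöstrand, *Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances*, Open Math. J. 1 (2008).

[FS] F. Faure, J. Sjöstrand, *Upper bound on the density of Ruelle resonances for Anosov flows*, Comm. Math. Phys. 308 (2011).

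[FT1] F. Faure, M. Tsujii, *Band structure of the Ruelle spectrum of contact Anosov flows*, arXiv:1301.5525.

[FT2] F. Faure, M. Tsujii, *Micro-local analysis of contact Anosov flows and band structure of the Ruelle spectrum*, arXiv:2102.11196.

[GS] M. Goldstein, W. Schlag, *Hölder continuity of the integrated density of states for quasi-periodic Schrödinger equations and averages of shifts of subharmonic functions*, Ann. of Math. 154 (2001).

[HS] M. Hager, J. Sjöstrand, *Eigenvalue asymptotics for randomly perturbed non-selfadjoint operators*, Math. Ann. 342 (2008).

[HSY] B. Hunt, T. Sauer, J. Yorke, *Prevalence: a translation-invariant "almost every" on infinite-dimensional spaces*, Bull. Amer. Math. Soc. 27 (1992).

[JT] L. Jin, Z. Tao, *Counting Pollicott–Ruelle resonances for Axiom A flows*, arXiv:2306.02297.

[JZ] L. Jin, M. Zworski, *A local trace formula for Anosov flows*, with an appendix by F. Naud, arXiv:1411.6177.
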